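\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def\eps{\varepsilon}
\def\D{\partial}
\def\R{\operatorname{Re}}
\def\I{\operatorname{Im}}
\def\dv{\operatorname{div}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title{Transition of symmetric shear flows in a three-dimensional channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study what the Tollmien--Schlichting instability of plane Poiseuille flow, and of other symmetric channel flows, can lead to as the viscosity $\nu$ tends to zero. We construct smooth Navier--Stokes solutions that start exactly from the laminar flow, are perturbed by a force smaller than every power of $\nu$, and reach a wall shear $\nu^{-1+o(1)}$ and a dissipation rate $\nu^{o(1)}$. These are the exponents of developed wall turbulence; the laminar values are $1$ and $\nu$. The central step is a secondary instability theorem: with no force at all, an oblique Tollmien--Schlichting wave deforms the laminar flow into a profile that is unstable for the Euler equations. This inviscid instability then starts an arbitrarily long chain of unstable viscous sublayers.
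\end{abstract}

\tableofcontents

\section{Introduction}

Channel flow is laminar at low Reynolds number and turbulent at high Reynolds number, although its laminar profile is stable for an ideal fluid. Heisenberg, Tollmien and Lin explained that viscosity itself creates growing modes, and Grenier, Guo and Nguyen \cite{GGN} proved this for symmetric profiles. These modes, the Tollmien--Schlichting waves, are long and grow slowly. Wall turbulence is a much more violent state: its wall shear is nearly proportional to the Reynolds number, and its dissipation hardly depends on viscosity. The problem of transition is to get from the first to the second. We prove that the Navier--Stokes equations contain such a path.

Let $\Omega=\TT^2\times[0,2]$, with horizontal variable $x=(x_1,x_2)$ of periods $L_1,L_2$ and vertical variable $z$. Given a horizontal unit vector $e$, we consider
\begin{equation}\label{NS}
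\D_tu+u\cdot\nabla u+\nabla p-\nu\Delta u=-\nu U''(z)e+f,\qquad \dv u=0,\qquad u_{|z=0,2}=0 .
\end{equation}
When $f=0$, the laminar flow $U(z)e$ is a steady solution. We assume that $U$ is analytic and symmetric about $z=1$, with
\begin{equation}\label{hypU}
U(0)=0,\qquad U'>0\ \text{ on }[0,1),\qquad U''(1)<0 .
\end{equation}
For plane Poiseuille flow, $U=z(2-z)$ and the driving term is a constant pressure gradient.

\bigskip
{\bf The primary instability.} Recent work on Poiseuille flow describes the neutral curves and the bifurcating travelling waves \cite{LWZ}, and encloses the critical Reynolds number \cite{WB}; see also the computations in \cite{BDG}. At fixed viscosity, spectral instability implies nonlinear instability \cite{FPS}, but this gives no information on the size reached as $\nu\to0$. For Euler-stable layers above a wall, Grenier and Nguyen \cite{GN3} and Bian and Grenier \cite{BG} follow the waves up to amplitudes of about $\nu^{1/4}$, using a force of size $\nu^N$. In experiments and computations, the waves then break down through a fast three-dimensional secondary instability \cite{OP,Her}. We know of no published proof of such a breakdown.

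\bigskip
{\bf Viscous sublayers.} An inviscid instability slips along the wall and so creates a thin viscous sublayer, which may be unstable in turn \cite{Gr,GN1}. Grenier and Nguyen \cite{GN2} proposed that this leads to a cascade of thinner and thinner layers. Starting from an Euler-unstable Prandtl layer, they constructed the sublayer of thickness $\nu^{3/4}$. Bian and Grenier \cite{BG} added one more instability and reached $\nu^{13/16}$. The natural end of the cascade is Kato's scale $\nu$ \cite{Kato}, where the local Reynolds number is of order one. Numerical evidence on whether this scale is reached is divided \cite{Ng,CB}.

\bigskip
Our main theorem starts from a flow that has no boundary layer and need not have any inviscid instability, and ends at Kato's scale.

\begin{theorem}\label{main}
Let $U$ be as above. There are constants $L_1,L_2,R_0>0$ and a function $\eps(\nu)\to0$ with the following property. Set
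$$e=\big(\sqrt{1-\nu^2R_0^2},\ \nu R_0,\ 0\big).$$
For every small $\nu$, there is a smooth solution $u^\nu$ of \eqref{NS} on $[0,T^\nu]\times\Omega$, with force $f^\nu$ and $T^\nu\le\nu^{-1}\log^2\nu$, such that
$$u^\nu(0)=Ue,\qquad |u^\nu|\le2\max U,\qquad \|f^\nu\|_{C^N}=\cO(\nu^N)\quad\text{for every }N .$$
At the time $T^\nu$,
\begin{equation}\label{shear}
\D_zu_1^\nu\ge\nu^{-1+\eps(\nu)}\quad\text{on a subset of the wall $z=0$ of area at least }\nu^{\eps(\nu)},
\end{equation}
\begin{equation}\label{diss}
\nu\int_{\{z\le\nu^{1-\eps(\nu)}\}}|\nabla u^\nu|^2\,dx\,dz\ \ge\ \nu^{\eps(\nu)} .
\end{equation}
\end{theorem}

The period cell has fixed size and makes an angle $\cO(\nu)$ with the flow. After a rotation, $u^\nu$ is simply a doubly periodic perturbation of $(U(z),0,0)$ in the infinite channel. The tilt lets the cell contain a Tollmien--Schlichting wave; for a fixed cell aligned with the flow, compare the stability theorem in \cite{CDLZ}.

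Three limitations should be stated. First, as in \cite{GN2,GN3,BG}, a negligible force is allowed, and we do not know how to remove it. Second, \eqref{shear} and \eqref{diss} hold at one instant. We prove neither sustained turbulence nor a violation of Kato's criterion, which concerns time integrals. Third, the construction is three-dimensional, and the corresponding planar problem remains open.

The passage from the viscous to the inviscid instability needs no force.

\begin{theorem}\label{secondary}
With the same $L_1,L_2,R_0$ and $e$, there is a smooth function $W(x_2,z)$, independent of $\nu$ and vanishing on the walls, such that:
\begin{itemize}
\item for small $\nu$, \eqref{NS} with $f=0$ has a smooth solution $u^0$ on $t\le0$ that converges to $Ue$ as $t\to-\infty$ and satisfies $u^0(0)=We_1+\cO(\nu)$;
\item the Euler equations linearized at $We_1$ have an exponentially growing mode in $\Omega$.
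\end{itemize}
\end{theorem}

The profile $W$, called a streak, is a small smooth perturbation of $U$. Its instability comes from the crest of the profile, whose height the wave modulates in the spanwise direction. We prove that this modulation is nonzero by continuing the wave analytically to Reynolds number zero. We then deduce the instability from real-variable estimates, by a normal family argument. No critical layer has to be analysed.

Several ideas are borrowed. The oblique reduction is a nonlinear form of Squire's transformation \cite{Sq}, in the long-wave scaling used for instance in \cite{DHW}. The pressure equation for streaks and its long-wave limit go back to Hocking \cite{Ho}; see also \cite{HH}. Analytic continuation of effective conductivities is familiar from \cite{GP}. Long-wave instability at an extremum of a boundary layer profile is known from \cite{CHT,GVD}. The construction of high order approximate solutions follows Grenier \cite{Gr}, and localized packets in a slowly varying layer appear in \cite{BG}.

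~\\
{\bf Notation.} We write $u=(u_h,u_3)$, and $\rho$ is the distance to the walls. Constants in $\lesssim$, $\approx$ and $\cO(\cdot)$ are independent of $\nu$. We write $A\prec B$ if $|A|\le C_\beta\nu^{-\beta}B$ for every $\beta>0$. Bounds on derivatives are meant for all orders, with constants depending on the order. The Leray projector is $\PP$.

\section{Strategy of proof}

\subsection{Operators}

A vector field is \emph{admissible} if it is smooth, divergence free, and zero on the walls. We set
$$NS(u):=\D_tu+u\cdot\nabla u-\nu\Delta u+\nu U''e .$$
We look for admissible fields such that $NS(u)$ is a gradient up to a very small remainder. That remainder is the force.

We shall linearize the Euler equations at horizontal flows $V$ of two kinds, both zero on the walls:
\begin{itemize}
\item[(A)] $V=W(x_2,z)e_1$ in the channel. Here $\nabla_\perp=(\D_2,\D_z)$.
\item[(B)] $V=(V_1,V_2,0)(z)$ on the half line $z\ge0$, with all derivatives decaying exponentially. Here $\nabla_\perp=(0,\D_z)$.
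\end{itemize}
Write $w_\perp=(w_2,w_3)$. For fields proportional to $e^{\zeta t+i\xi x_1}$ with $\R\zeta>0$, and with $\sigma:=\zeta+i\xi V_1$, the linearized equations are
\begin{equation}\label{Euler}
\sigma w+(w_\perp\cdot\nabla_\perp)V+(i\xi p,\nabla_\perp p)=f,\qquad i\xi w_1+\nabla_\perp\cdot w_\perp=0,
\end{equation}
with $w_3=0$ on the walls. The first equation gives $w_3$, $w_2$ and $w_1$ successively in terms of $p$ and $f$. The remaining conditions become
\begin{equation}\label{press}
\nabla_\perp\cdot\big(\sigma^{-2}(\nabla_\perp p-f_\perp)\big)-\xi^2\sigma^{-2}p=i\xi\sigma^{-2}f_1,\qquad \D_zp=f_3\ \text{ on the walls}.
\end{equation}
For $f=0$, $\xi=\alpha$ and $\zeta=\lambda=-i\alpha c$, this is the Rayleigh equation
\begin{equation}\label{Ray}
\nabla_\perp\cdot(F\nabla_\perp p)=\alpha^2Fp,\qquad F=(c-V_1)^{-2},\qquad \D_zp=0\ \text{ on the walls}.
\end{equation}
On a wall, such a mode has the slip velocity $w_1=p/c$.

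An \emph{oscillating mode} of $V$ is a smooth solution of \eqref{Ray} with $\alpha>0$, $\I c>0$ and $\R c\ne0$, such that $p$ does not vanish identically on $z=0$. In case (B) we also require exponential decay.

\subsection{Outline of the construction}

Sections \ref{secTS} and \ref{secStreak} construct $u^0$ and an oscillating mode of $We_1$. The slip of an oscillating mode is corrected by a sublayer whose profile has the form
\begin{equation}\label{Stokes}
V(Y)=\R\big[g\,(1-e^{-\sqrt\lambda\,Y})\big],\qquad g=(1,g_2,0),\quad \R\lambda>0,\quad\I\lambda\ne0 .
\end{equation}
We call these \emph{Stokes profiles}. Section \ref{secStokes} shows that each of them has an oscillating mode, so the process can be repeated.

To describe the repetition, fix a small $\eta>0$. The final time is taken to be $t=0$.

\begin{definition}
Let $\nu\le\ell\le L\le1$, $0<v\le1$ and $S\subset\TT^2$, all depending on $\nu$. A family of admissible fields $u$, defined for $t\le0$, \emph{has a layer} $(\ell,L,v,S)$ if, for some Stokes profile $V$ independent of $\nu$,
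\begin{align}
\D_{t,x}^j\D_z^ku&\prec L^{-|j|}\min(\rho+\ell,L)^{-k}&&\text{everywhere},\label{L1}\\
v^{-1}u(0,x,z)-V(z/\ell)&\prec\nu^\eta(1+z/\ell)&&\text{for }x\in S .\label{L2}
\end{align}
\end{definition}

Thus $\ell$ is the thickness of the layer, $L$ its horizontal scale and $v$ its velocity. The inductive step is the following.

\begin{proposition}\label{step}
Let $N\ge1$, $0<\eta\le1/4$, and let $u$ be an admissible family of one of two kinds.
\begin{itemize}
\item[(A)] $u$ has uniformly bounded derivatives and equals $u^0$ for $t\ge-2\nu^{-1/2}$. Set $\ell=v=1$, $S=\TT^2$ and $h=\delta=\nu^{1/2}$.
\item[(B)] $u$ has a layer $(\ell,L,v,S)$, and
\begin{equation}\label{cond}
h:=(\ell/L)^{1/2}\lesssim v^2\nu^\eta,\qquad \delta:=\Big(\frac{\nu}{v\ell}\Big)^{1/2}\lesssim v\nu^{2\eta}.
\end{equation}
\end{itemize}
Then there is an admissible family $u'$, equal to $u$ for $t\le-2\nu^{-1/2}$, such that $u'-u\prec\nu^\eta$ and $NS(u')-NS(u)$ is a gradient up to $\cO(\nu^N)$ in $C^N$. Moreover, $u'$ has a layer $(\ell',L',v',S')$ with
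$$\ell'\approx\delta\ell,\qquad L'\approx\ell,\qquad v'=\nu^\eta v,\qquad |S'|\gtrsim\nu^{2\eta}|S| .$$
\end{proposition}

Each step loses only a factor $\nu^\eta$ in velocity, and roughly takes the square root of the local Reynolds number. Section \ref{secLin} contains the linear theory needed for Proposition \ref{step}, and Section \ref{secEnd} completes the proofs.

\section{Oblique Tollmien--Schlichting waves}\label{secTS}

In this section and in Section \ref{secStreak}, we write $x$ for $x_2$ and use $y=z-1\in[-1,1]$. Then $U$ is even and $U=U_m-\kappa y^2+\cO(y^4)$ with $\kappa>0$.

\subsection{Reduction to a fixed Reynolds number}

Let $q=(q_2,q_3)$ and $W$ be functions of $(\tau,x,y)$, zero on the walls, that solve
\begin{equation}\label{reduced}
\begin{aligned}
\D_\tau q+q\cdot\nabla q+\nabla\pi-\Delta q&=-R\,U''e_2,\qquad\dv q=0,\\
\D_\tau W+q\cdot\nabla W-\Delta W&=-U'' .
\end{aligned}
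\end{equation}
Substitution shows that, for $R=R_0$ and $e$ as in Theorem \ref{main},
\begin{equation}\label{u0}
u^0(t)=\big(\sqrt{1-\nu^2R_0^2}\;W,\ \nu q\big)_{|\tau=\nu t}
\end{equation}
solves \eqref{NS} with $f=0$. System \eqref{reduced} does not contain $\nu$. Its laminar solution is $(RUe_2,U)$.

Let $L_{k,R}$ be the linearization of the first equation at $RUe_2$, acting at wave number $k$. Let $M_{k,R}=\D_y^2-k^2-ikRU$, with Dirichlet conditions. From \cite[Theorem 1.1]{GGN} we use only the following fact.

\medskip\noindent
\emph{For some $k,R>0$, the operator $L_{k,R}$ has an eigenvalue with positive real part whose stream function is even in $y$.}
\medskip

\noindent By continuity of isolated eigenvalues, this holds on an open set of $(k,R)$.

\subsection{The second harmonic on the centerline}

Let $\lambda$ be an eigenvalue of $L_{k,R}$ with eigenfunction $q^{(1)}=(\phi',-ik\phi)$, where $\phi$ is even. The first two harmonics of the corresponding nonlinear wave solve
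\begin{equation}\label{harm}
\begin{aligned}
(\lambda-M_{k,R})f_1&=ik\phi U',\\
(2\lambda-L_{2k,R})q^{(2)}&=-\PP(q^{(1)}\cdot\nabla q^{(1)}),\\
(2\lambda-M_{2k,R})f_2&=-q^{(1)}\cdot\nabla f_1-q^{(2)}_3U',
\end{aligned}
\end{equation}
where $\nabla=(ik,\D_y)$ on the right-hand sides. We call $\lambda$ \emph{good} if the three operators on the left are invertible and
$$B:=f_2(0)+\frac{f_1'(0)^2}{4\kappa}\ne0 .$$
The function $f_1$ is odd. Since $B$ is homogeneous of degree two in $\phi$, the normalization of $\phi$ does not matter.

\begin{lemma}\label{good}
There are $k,R_0>0$ such that $L_{k,R_0}$ has a good eigenvalue with positive real part.
\end{lemma}

\begin{proof}
\emph{The case $R=0$.} The even Stokes eigenfunctions are
$$\phi=\cos my-\cos m\,\frac{\cosh ky}{\cosh k},\qquad\lambda=-k^2-m^2,\qquad m\tan m=-k\tanh k .$$
There is one root $m=m_j(k)$ in each interval $((j-\frac12)\pi,j\pi)$, $j\ge1$. It is analytic in $k>0$. The eigenvalues are simple, and their gaps tend to infinity with $j$. Since $m$ is not a multiple of $\pi/2$, the operator $\lambda-M_{k,0}$ is invertible.

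Fix $j$ and let $k\to\infty$. Then $m\to m_\infty=(j-\frac12)\pi$ and $\cos m=\cO(1/k)$. Hence $\phi,\phi'=\cO(1)$, $\phi''=\cO(k)$, and $\phi\to\cos m_\infty y$ uniformly. Write $f_1=ikg$, so that
$$g''+m^2g=-\phi U',\qquad g(0)=g(1)=0 .$$
As $\sin m_\infty\ne0$, the function $g$ converges in $C^1$. Testing the limit equation against $\cos m_\infty y$ gives
$$g'(0)\to\int_0^1U'(y)\cos^2(m_\infty y)\,dy<0 .$$

Next, $-L_{2k,0}$ and $-M_{2k,0}$ are self-adjoint and at least $4k^2$, while $2\lambda=-2k^2+\cO(1)$. The last two operators in \eqref{harm} are therefore at least $k^2$. Since $q^{(1)}\cdot\nabla=ik(\phi'-\phi\D_y)$, we have
$$q^{(1)}\cdot\nabla q^{(1)}=\big(ik(\phi'^2-\phi\phi''),0\big)=\cO(k^2),\qquad q^{(1)}\cdot\nabla f_1=\cO(k^2).$$
Energy estimates give $\|q^{(2)}\|_{L^2}+\|f_2\|_{L^2}\lesssim1$ and $\|f_2'\|_{L^2}\lesssim k$. Thus $|f_2(0)|\lesssim k^{1/2}$, and
$$B=-\frac{k^2g'(0)^2}{4\kappa}+\cO(k^{1/2})\ne0$$
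for large $k$. By the analytic Fredholm theorem in the variable $k$, the $j$th eigenvalue is good outside a discrete set of $k$. So for all but countably many $k$, every even Stokes eigenvalue is good.

\emph{Continuation in $R$.} Choose such a $k$ for which there is also an unstable even mode at some $R_1>0$. On even stream functions, $L_{k,R}$ is the self-adjoint operator $L_{k,0}$ plus $R$ times a bounded operator. Let $R$ range over the complex disc $|R|<R_1+1$. A vertical line in the left half plane, through the middle of a sufficiently large Stokes gap, meets no spectrum for any such $R$. The eigenvalues to its right are then the roots of a polynomial of fixed degree with coefficients holomorphic in $R$.

These roots are simple at $R=0$. Outside the discrete zero set of the discriminant, they form a finite covering of the disc, on which eigenfunctions can be chosen locally holomorphic. Every component of the covering has a point above $R=0$, and that point is good. By the analytic Fredholm theorem and the identity theorem, the points that are not good form a countable set. We take for $R_0$ a real number close to $R_1$, outside the countably many exceptional values.
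\end{proof}

\subsection{The nonlinear wave}

Fix $k$, $R_0$ and $\lambda$ as in Lemma \ref{good}.

\begin{lemma}\label{ancient}
There is $\gamma>0$ such that, for every small $a>0$, system \eqref{reduced} has a smooth solution on $\tau\le0$, of period $2\pi/k$ in $x$, that differs from the laminar one by $\cO(ae^{\gamma\tau})$ with all derivatives. At $\tau=0$, in every $C^m$ norm,
\begin{equation}\label{Wexp}
W=U+aW_1+a^2W_2+\cO(a^3),
\end{equation}
where $W_1=2\R(f_1e^{ikx})$ and $W_2=2\R(f_2e^{2ikx})+f_0(y)$ for some smooth $f_0$.
\end{lemma}

\begin{proof}
To the laminar solution we add
$$2a\R\big(e^{\lambda\tau+ikx}(q^{(1)},f_1)\big)+2a^2\R\big(e^{2\lambda\tau+2ikx}(q^{(2)},f_2)\big)+a^2e^{2\tau\R\lambda}(q^{(0)},f_0).$$
The last term is independent of $x$. It is found by inverting $2\R\lambda-\D_y^2$. The sum solves \eqref{reduced} up to an error $\cO(a^3e^{3\tau\R\lambda})$.

The linearization $\mathcal A$ of \eqref{reduced} is sectorial with compact resolvent. Choose $\gamma\in(0,\R\lambda)$ such that the line $\R\zeta=\gamma$ contains no spectrum. Integrate forward from $-\infty$ on the spectral subspace to the left of this line, and backward from $0$ on the finite-dimensional subspace to its right. This gives a right inverse of $\D_\tau-\mathcal A$ on functions that are $\cO(e^{\gamma\tau})$. The usual contraction argument \cite[Chapter 5]{Henry} yields a correction of size $\cO(a^3e^{\gamma\tau})$. Parabolic regularity gives the same bound on its derivatives.
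\end{proof}

From now on $W$ denotes the profile at $\tau=0$. For small $a$, it is positive inside the channel. Since $W_1(x,0)=0$, setting $y=as$ gives, locally uniformly as $a\to0$,
\begin{equation}\label{crest}
a^{-2}(W-U_m)\to G(x)-\kappa\big(s-s_0(x)\big)^2 ,
\end{equation}
where $s_0=\D_yW_1(x,0)/2\kappa$ and
\begin{equation}\label{G}
G(x)=W_2(x,0)+\frac{(\D_yW_1(x,0))^2}{4\kappa}=G_0+2\R(Be^{2ikx})
\end{equation}
for a real constant $G_0$. So $G$ is the height of the crest, and Lemma \ref{good} says that it is not constant.

\section{Rayleigh equation}

\subsection{Instability of the streak}\label{secStreak}

\begin{proposition}\label{streak}
For all small $a$, the flow $We_1$ has an oscillating mode whose period in $x_2$ is a multiple of $2\pi/k$.
\end{proposition}

\begin{proof}
Let $\langle\cdot\rangle$ be the mean over one period in $x$, and write $\iint=\langle\int_{-1}^1\cdot\,dy\rangle$. For $c\notin[\min W,\max W]$, let $F=(c-W)^{-2}$ and consider the cell problem
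\begin{equation}\label{cell}
\iint F\,(e_2+\nabla\chi)\cdot\nabla\psi=0\quad\text{for all periodic }\psi\in H^1,
\end{equation}
where $\chi\in H^1$ is periodic with mean zero. Multiplication by $F$ is an isomorphism of $H^1$. After this change of test function, the form $\iint F\nabla\chi\cdot\nabla\psi$ is a compact perturbation of a coercive form. So \eqref{cell} is Fredholm of index zero. It is invertible for real $c>\max W$, hence for all $c$ outside a discrete set. The functions
$$A(c)=\iint F,\qquad K(c)=\iint F\,(1+\D_x\chi)$$
are meromorphic, commute with complex conjugation, and are positive for real $c>\max W$.

\medskip\noindent
{\bf Step 1: real phase speeds.} Put $c=U_m+a^2c'$, with $c'>\max G$ real and fixed. We claim that
\begin{equation}\label{Pi}
\frac AK\to\Pi(c'):=\big\langle(c'-G)^{-3/2}\big\rangle\big\langle(c'-G)^{3/2}\big\rangle\qquad\text{as }a\to0 .
\end{equation}
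By \eqref{hypU}, \eqref{Wexp} and \eqref{crest}, we have $c-W\approx a^2+y^2$ and $|\D_xW|\lesssim a|y|+a^2$. In particular $|\D_xF|\lesssim F$. Let $J(x)=\int_{-1}^1F\,dy$. By dominated convergence,
$$a^3J\to\frac{\pi}{2\sqrt\kappa}(c'-G)^{-3/2}$$
uniformly in $x$. Since $A=\langle J\rangle$, it suffices to prove that $K\langle1/J\rangle\to1$.

Here $F>0$, so $K=\min_\chi\iint F|e_2+\nabla\chi|^2$. Restricting to $\chi=\chi(x)$ gives $K\le1/\langle1/J\rangle$. For the lower bound, set
$$\Psi=J^{-1}\int_{-1}^yF,\qquad \mathbf j=(\D_y\Psi,-\D_x\Psi).$$
The field $\mathbf j$ is divergence free and tangent to the walls, and $\iint\mathbf j\cdot(e_2+\nabla\chi)=1$. The Cauchy--Schwarz inequality gives $1\le K\iint|\mathbf j|^2/F$. Now $\iint(\D_y\Psi)^2/F=\langle1/J\rangle\approx a^3$, whereas
$$|\D_x\Psi|\lesssim\min(\Psi,1-\Psi)\lesssim\frac{a^3}{(a+|y|)^3},\qquad\text{so}\qquad\iint\frac{(\D_x\Psi)^2}F\lesssim a^5 .$$
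This proves \eqref{Pi}.

\medskip\noindent
{\bf Step 2: complex phase speeds.} We claim that, for all small $a$, the ratio $A/K$ takes a negative real value in $\{\I c>0\}$.

Suppose that this fails along a sequence $a\to0$. Regard $A/K$ as a function of $c'$ in the slit plane $\mathbb C\setminus(-\infty,1+\max G]$. It omits the negative axis there, by conjugation symmetry and by its positivity for real $c'$. By the open mapping theorem, it also omits $0$ and $\infty$. These functions form a normal family, by Montel's theorem. By \eqref{Pi} and Vitali's theorem, they converge to $\Pi$ throughout the slit plane. By Hurwitz's theorem, $\Pi$ has no zero there.

On the other hand, $B\ne0$ in \eqref{G}. At $c'=G_0+2i|B|r$ with $r>0$, we find
$$\Pi=\big\langle(r+i\cos\theta)^{-3/2}\big\rangle\big\langle(r+i\cos\theta)^{3/2}\big\rangle,$$
with means taken over $\theta$. The second factor is real, and it is positive for large $r$. As $r\to0$ it tends to $\cos(3\pi/4)\langle|\cos\theta|^{3/2}\rangle<0$. It therefore vanishes at some $r>0$, a contradiction.

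\medskip\noindent
{\bf Step 3: long waves.} Fix a small $a$. The function $A/K$ is not constant, so it takes negative values at uncountably many points of the upper half plane. Choose such a point $c_0$ at which \eqref{cell} is invertible and $K\neq0$. Then $K+r^2A$ has an isolated zero at $c_0$, for some $r>0$.

We look for a solution of \eqref{Ray} with $\alpha=r\beta$, in the form $p=e^{i\beta x}(1+\varphi)$, where $\varphi$ is periodic with mean zero. The weak formulation is
$$\iint F\big(\nabla\varphi+i\beta(1+\varphi)e_2\big)\cdot(\nabla\psi-i\beta\psi e_2)+\alpha^2\iint F(1+\varphi)\psi=0$$
for all periodic $\psi$. For $c$ near $c_0$ and small $\beta$, the equations with mean zero $\psi$ determine $\varphi=i\beta\chi+\cO(\beta^2)$ in $H^1$, holomorphically in $c$. The remaining equation, for $\psi=1$, is
$$\beta^2\big(K(c)+r^2A(c)+\cO(\beta)\big)=0 .$$
By Rouch\'e's theorem it has a root near $c_0$. We take $\beta=k/n$ with $n$ a large integer.

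The solution $p$ is smooth, by elliptic regularity. Its trace on the lower wall is nonzero, because $\varphi$ is small in $H^1$. Finally, the imaginary part of the identity $\iint F(|\nabla p|^2+\alpha^2|p|^2)=0$ shows that $\R c$ is a weighted mean of $W$. Hence $\R c>0$.
\end{proof}

We now fix $a$, small enough that also $|W|\le\frac32\max U$ for all $\tau\le0$. We take for $L_1$ and $L_2$ the periods of the mode just constructed. Together with \eqref{u0} and Lemma \ref{ancient}, this proves Theorem \ref{secondary}.

\subsection{Instability of Stokes profiles}\label{secStokes}

\begin{proposition}\label{stokesmode}
Every Stokes profile has an oscillating mode.
\end{proposition}

\begin{proof}
We have $V_1=1-e^{-b_1z}\cos b_2z$, with $b_1>0$ and $b_2\ne0$. This function has a unique global maximum $V_m>1$, at an interior point where $V_1''=-2\kappa_0<0$. Put $c=V_m+\alpha^{2/3}s$, with $s$ in a compact subset of the upper half plane, and let $F_\infty=(c-1)^{-2}$. On the scale $\alpha^{1/3}$ around the maximum, $c-V_1$ is a parabola to leading order. Therefore, as $\alpha\to0$,
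$$\alpha\int_0^\infty(1+z)|F-F_\infty|\lesssim1,\qquad\int_0^\infty(1+z)|F^{-1}-F_\infty^{-1}|\lesssim1,$$
and
$$\alpha\int_0^\infty(F-F_\infty)\to\int_{\mathbb R}\frac{dy}{(s+\kappa_0y^2)^2}=\frac{\pi}{2\sqrt{\kappa_0}}\,s^{-3/2}.$$

In terms of $Z=e^{\alpha z}(p,Fp'/\alpha)$, the Rayleigh equation reads
$$Z'=\alpha(Q+1)Z,\qquad Q=\begin{pmatrix}0&F^{-1}\\F&0\end{pmatrix}.$$
The limit matrix $Q_\infty$ has eigenvalues $\pm1$. The decaying solution $p$ is given by the Volterra equation
$$Z(z)=\begin{pmatrix}1\\-F_\infty\end{pmatrix}-\alpha\int_z^\infty e^{-\alpha(y-z)(Q_\infty+1)}(Q-Q_\infty)Z\,dy .$$
The matrix exponential is bounded, and equals $1+\cO(\alpha y)$. By Gronwall's lemma, $Z$ is bounded and holomorphic in $s$. Replacing the exponential by $1$ costs $\cO(\alpha)$. It follows that $Z_1=1+\cO(\alpha)$, and then
$$Z_2(0)\to-(V_m-1)^{-2}-\frac{\pi}{2\sqrt{\kappa_0}}\,s^{-3/2}.$$
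The limit has a zero on the ray $\arg s=2\pi/3$. By Hurwitz's theorem, for small $\alpha$ there is a solution with $p'(0)=0$. It has $\I c>0$, $\R c>0$ and $p(0)\ne0$.
\end{proof}

\section{Resolution of the linearized equations}\label{secLin}

Throughout this section $u$ is as in Proposition \ref{step}. In case (A), $V=We_1$. In case (B), $V$ is the profile of the layer. We fix an oscillating mode of $V$, with wave number $\alpha$.

\subsection{Scaling and function spaces}

In case (B), we first change $\ell$ by a factor $1+\cO(\ell)$ so that $e^{i\alpha x_1/\ell}$ is periodic on $\TT^2$. This preserves \eqref{L1}, \eqref{L2} and \eqref{cond}, because $zV'(z)$ is bounded and $\ell\lesssim\nu^{2\eta}$.

We measure lengths in units of $\ell$, velocities in units of $v$, and times in units of $\ell/v$. We keep the names $t,x,z,\rho,S$, and call $\bar u$ the rescaled flow. The channel now has height $H=2/\ell$, and the viscosity is $\delta^2$. The linearized operator is
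$$Lin(w):=\D_tw+\bar u\cdot\nabla w+w\cdot\nabla\bar u-\delta^2\Delta w .$$

Introduce the weight
$$d(z)=\Big(\frac1{z+\delta}+\frac1{H-z+\delta}+h\Big)^{-1}\approx\min(\rho+\delta,h^{-1}),$$
which satisfies $|d^{(k)}|\lesssim d^{1-k}$, and the set
$$\cK=\{(t,x):\ -2/h\le t\le0,\ \operatorname{dist}(x,S)\le2/h\}.$$
A \emph{term} is an expression
$$t^m\,e^{\Lambda t+in\alpha x_1}f(t,x,z),\qquad m\in\mathbb N,\quad\R\Lambda>0,\quad n\in\mathbb Z,$$
where $m,\Lambda,n$ are independent of $\nu$. The \emph{coefficient} $f$ is smooth on $t\le0$, vanishes for $t\le-2/h$, and obeys the following bounds.
\begin{itemize}
\item In case (A), $f$ is independent of $x_1$, and $\D_t^i\D_2^j\D_z^kf\prec h^id^{-k}$.
\item In case (B) with $n=0$ (a \emph{mean term}), $\D_{t,x}^j\D_z^kf\prec h^{|j|}d^{-k}$.
\item In case (B) with $n\ne0$ (a \emph{wave term}), $f$ is supported in $\cK\times[0,H]$, and $\D_{t,x}^j\D_z^kf\prec h^{|j|}d^{-k}(1+z)^{-i}$ for every $i$.
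\end{itemize}
Let $\cC$ be the class of sums of a fixed finite number of terms. It is stable under products and conjugation, and under $\D_t$, $\nabla_h$, $d\,\D_z$ and $\delta^2\Delta$. In case (B), $H$ is at least a negative power of $\nu$, so wave terms are $\cO(\nu^\infty)$ where $z\gtrsim H$.

A vector term is \emph{solenoidal} if it is divergence free and its third component vanishes on the walls. We use the same word for sums of such terms. Finally, we set
$$Eul(w):=\D_tw+V\cdot\nabla w+w\cdot\nabla V,$$
with the convention that $V$ is replaced by $0$ when $w$ is a mean term.

\begin{lemma}\label{freeze}
If $w\in\cC$ is solenoidal and $w'\in\cC$, then $w\cdot\nabla w'\in\cC$. Moreover,
$$Lin(w)-Eul(w)+\delta^2\Delta w\in\nu^\eta\cC .$$
\end{lemma}

\begin{proof}
Write $w\cdot\nabla=w_h\cdot\nabla_h+(w_3/d)\,d\D_z$. Since $\D_zw_3=-\dv_hw_h$ and $w_3=0$ on the walls, we have $w_3/d\in\cC$. This proves the first claim. For a mean term, the same argument gives $w_3\prec\min(h\rho,1)\lesssim hd$ and $w_3/d\in h\cC$.

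For the second claim, let $D=\bar u-V$. This field is divergence free and vanishes at $z=0$. In case (A), \eqref{u0} shows that $D/h$ obeys the bounds of a coefficient for $-2/h\le t\le0$, and $D$ vanishes on both walls. The claim follows as above.

In case (B), \eqref{L1} becomes
\begin{equation}\label{ubar}
\D_{t,x}^j\D_z^k\bar u\prec v^{-1}(h^2/v)^{|j|}\min(\rho+1,h^{-2})^{-k}.
\end{equation}
In particular, $v\bar u$ obeys the bounds of a solenoidal mean coefficient. If $w$ is a mean term, every term in $\bar u\cdot\nabla w+w\cdot\nabla\bar u$ contains a horizontal derivative of a coefficient, or a third component divided by $d$. The sum thus lies in $(h/v)\cC\subset\nu^\eta\cC$.

If $w$ is a wave term, we claim that on $\cK\times[0,H]$
\begin{equation}\label{Dbound}
\D_{t,x}^j\D_z^kD\prec\nu^\eta h^{|j|}(1+z).
\end{equation}
For $j\ne0$ this follows from \eqref{ubar} and \eqref{cond}. For $j=0$, $t=0$ and $x\in S$, we interpolate on unit intervals in $z$ between \eqref{L2} and the bound $\D_z^iD\prec v^{-1}$. Since $i$ can be arbitrarily large, the loss is an arbitrarily small power of $\nu$. The case $|j|=1$ then extends the estimate from $\{0\}\times S$ to $\cK$.

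The rapid decay of $w$ absorbs all powers of $1+z$, and $D_3=-\int_0^z\dv_hD_h$. So \eqref{Dbound} gives $D\cdot\nabla w+w\cdot\nabla D\in\nu^\eta\cC$.
\end{proof}

\subsection{The inviscid problem}

In the next two lemmas, $E=e^{\zeta t+in\alpha x_1}$ with $\R\zeta>0$.

\begin{lemma}\label{inviscid}
Let $Ef$ be a vector term. For $\zeta$ outside a discrete set independent of $\nu$, there is a solenoidal term $w^0$, with the same factor $E$, such that $Eul(w^0)-Ef$ is a gradient modulo $h\cC$. The coefficients of $w^0$, of the pressure and of the error are meromorphic in $\zeta$. The orders of their poles are bounded independently of $\nu$, and their bounds are locally uniform away from the poles.
\end{lemma}

\begin{proof}
{\bf Mean terms.} Take $w^0=\zeta^{-1}E\,\PP f$. The projector commutes with $\D_{t,x}$ and with dilations. By Schauder's estimates, it is bounded on $C^\beta(\Omega)$ in the original variables, for $0<\beta<1$. Since $\ell\delta\gtrsim\nu$, we get $\D_{t,x}^j\PP f\prec h^{|j|}\nu^{-\beta}$. As $\beta$ is arbitrary, $\D_{t,x}^j\PP f\prec h^{|j|}$. The vertical derivatives are estimated by induction, using
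$$\D_z(\PP f)_3=-\dv_h(\PP f)_h,\qquad\D_z(\PP f-f)_h=\nabla_h(\PP f-f)_3 .$$
The only error comes from $\D_tf$, and it lies in $h\cC$.

\medskip\noindent
{\bf All other terms.} We solve \eqref{Euler} with $\xi=n\alpha$. The variable $t$, and in case (B) also $x$, is treated as a parameter. In case (B), we first cut $f$ off at height $H/2$ and work on the half line.

Let $n\ne0$. In the weak form of \eqref{press}, replace the test function $\psi$ by $\sigma^2\psi$. The bilinear form becomes
$$\int\nabla_\perp p\cdot\nabla_\perp\psi+\xi^2p\psi+2\sigma^{-1}(\nabla_\perp\sigma\cdot\nabla_\perp p)\,\psi .$$
It is independent of $\nu$ and holomorphic in $\zeta$. The last term is compact on $H^1$, also on the half line, because $\nabla_\perp\sigma$ decays. It is small for large $\zeta$. The inverse is therefore meromorphic, and away from its poles $\|p\|_{H^1}\lesssim\|f\|_{L^2}$. For $n=0$, which occurs only in case (A), \eqref{press} is the ordinary Neumann problem and the same bound holds.

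Derivatives in the parameters commute with this solution operator. In case (A), differentiating in $x_2$ gives $H^1$ bounds on every $\D_2^jp$. Now use
\begin{equation}\label{system}
\D_zp=f_3-\sigma w_3,\qquad\D_zw_3=-i\xi w_1-\D_2w_2,
\end{equation}
where the last term is absent in case (B). Recall that $w_1,w_2$ are algebraic in $f$, $p$, $\D_2p$ and $w_3$. By \eqref{system}, $p$ and $w_3$ and all their tangential derivatives lie in $H^1$, and so are bounded. Differentiating \eqref{system} gives the weighted bounds on vertical derivatives, by induction.

In case (B), \eqref{system} is an ordinary differential system for $(p,w_3)$. Its matrix converges exponentially to a matrix with eigenvalues $\pm\xi$, and its source decays rapidly. A bounded solution therefore decays rapidly. The support in $(t,x)$ is preserved.

In case (A) we take $w^0=Ew$. In case (B), let $\phi=w_3/i\xi$ and $\psi=w_2/i\xi$, both cut off at height $H/2$, and take
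\begin{equation}\label{potential}
w^0=\big(-\D_z(E\phi)-\D_2(E\psi),\ \D_1(E\psi),\ \D_1(E\phi)\big).
\end{equation}
This term is solenoidal. Since $\D_z\phi=-w_1$ below the cutoff, it equals $Ew$ modulo $h\cC$. In both cases, every error either comes from a cutoff or contains a derivative of a coefficient with respect to a parameter. So the errors lie in $h\cC$.
\end{proof}

\subsection{The viscous sublayer}

\begin{lemma}\label{sublayer}
Let $w^0$ be a solenoidal term with factor $E$ and $m=0$. There is a solenoidal term $b$, with the same factor, such that $w^0+b$ vanishes on the walls and
$$Eul(b)-\delta^2\Delta(w^0+b)\in(h+\delta)\cC .$$
The map from the coefficient of $w^0$ to that of $b$ is linear and holomorphic in $\zeta$. If in addition $\D_z^kw^0\prec1$ at $t=0$, then at $t=0$
\begin{equation}\label{bshape}
b+w^0_{|z=0}\,e^{-\sqrt\zeta\,z/\delta}\prec\delta\qquad\text{for }z\le1/2 .
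\end{equation}
\end{lemma}

\begin{proof}
We treat the lower wall; the upper one is identical. Let $\theta(z)$ be a cutoff equal to $1$ for $z\le1/2$ and to $0$ for $z\ge1$. Put $Y=z/\delta$. The function $s=\theta\,\delta^2\D_z^2w_h^0$ has a coefficient whose $k$th derivative in $Y$ is $\prec(1+Y)^{-2-k}$. We solve
$$\zeta\varpi-\D_Y^2\varpi=s,\qquad\varpi_{|Y=0}=-w^0_{h|z=0}.$$
To do so, extend $s$ smoothly to $Y<0$ by a fixed extension operator, convolve with $e^{-\sqrt\zeta|Y|}/2\sqrt\zeta$, and add a multiple of $e^{-\sqrt\zeta Y}$. The solution $\varpi$ obeys the same bounds as $s$, and so do its tangential derivatives.

Let $\Phi=\int_0^z\varpi\,dz'$. These bounds show that $\theta\Phi$ and $z\theta\varpi$ belong to $\delta\cC$. Set
$$b=\big(\D_z(\theta\Phi),\ -\theta\dv_h\Phi\big).$$
This term is solenoidal, cancels the slip of $w^0$, and equals $(\theta\varpi,0)$ modulo $\delta\cC$.

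Modulo $(h+\delta)\cC$, the horizontal part of $\D_tb-\delta^2\Delta(w^0+b)$ is $(\theta^2-1)\delta^2\D_z^2w_h^0$. Once both walls have been treated, this is supported in $\rho\ge1/2$, where it lies in $\delta^2\cC$. In the vertical part,
$$\delta^2\D_z^2w_3^0=-\delta^2\D_z\dv_hw_h^0\in\delta\cC .$$
Also $V\cdot\nabla b+b\cdot\nabla V\in\delta\cC$, because $V$ and $\nabla_hV$ vanish on the wall and $b_3\in\delta\cC$.

Under the last hypothesis of the lemma, $s\prec\delta^2$, which gives \eqref{bshape}.
\end{proof}

\begin{proposition}\label{inverse}
For every vector field $\mathcal F\in\cC$, there is an admissible solenoidal $w\in\cC$ such that $Lin(w)-\mathcal F$ is a gradient modulo $\nu^\eta\cC$.
\end{proposition}

\begin{proof}
It suffices to treat one term $t^me^{\Lambda t+in\alpha x_1}f$. Write
$$t^me^{\Lambda t}=\frac{m!}{2\pi i}\oint\frac{e^{\zeta t}\,d\zeta}{(\zeta-\Lambda)^{m+1}},$$
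on a small fixed circle around $\Lambda$ that encloses no pole other than possibly $\Lambda$. For $\zeta$ on this circle, Lemmas \ref{freeze}, \ref{inviscid} and \ref{sublayer} show that $w^0+b$ solves the problem with source $Ef$. We integrate in $\zeta$.

The pole at $\Lambda$ has bounded order. So the resulting solution and error are $e^{\Lambda t+in\alpha x_1}$ times polynomials in $t$ of bounded degree. The coefficients of these polynomials are Laurent coefficients, which inherit the bounds that hold on the circle.
\end{proof}

\section{Construction of the cascade}\label{secEnd}

\subsection{One step}

\begin{proof}[Proof of Proposition \ref{step}]
We keep the scaled variables of Section \ref{secLin}. Let $e^{\lambda t+i\alpha x_1}\varphi$ be the velocity of the oscillating mode, which exists by Proposition \ref{streak} or \ref{stokesmode}. Normalize it so that its value on the wall is $g=(1,g_2,0)$. In case (A), this is done at one point $x_2=x_2^0$.

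Choose a cutoff $\chi(t,x)$ supported in $\cK$, with $\D^j\chi=\cO(h^{|j|})$, equal to $1$ where $t\ge-1/h$ and $\operatorname{dist}(x,S)\le1/h$. In case (A), it depends on $t$ only. The coefficient $\chi\varphi$ solves \eqref{Euler} with $f=0$. Let $w^0$ be the solenoidal term obtained from it as in the proof of Lemma \ref{inviscid}, and let $b$ be its corrector from Lemma \ref{sublayer}. Set
$$w^{(1)}=\nu^\eta\R(w^0+b).$$
By Lemmas \ref{freeze} and \ref{sublayer}, $Lin(w^{(1)})$ is a gradient modulo $\nu^{2\eta}\cC$.

Suppose that $w=w^{(1)}+\dots+w^{(M)}$ has been constructed, with each $w^{(i)}\in\nu^{i\eta}\cC$ real, admissible and solenoidal, and that
\begin{equation}\label{resid}
Lin(w)+w\cdot\nabla w\quad\text{is a gradient modulo }\nu^{(M+1)\eta}\cC .
\end{equation}
This holds for $M=1$. Apply Proposition \ref{inverse} to minus the error, and take the real part. This gives $w^{(M+1)}\in\nu^{(M+1)\eta}\cC$. By Lemma \ref{freeze}, the new quadratic terms lie in $\nu^{(M+2)\eta}\cC$. Hence \eqref{resid} can be achieved for every $M$.

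Let $u'$ be the flow whose rescaled form is $\bar u+w$. The factors $t^me^{\Lambda t}$ are bounded on $t\le0$. Returning to the original variables and taking $N$ derivatives costs a power of $\nu^{-1}$ that depends on $N$ but not on $M$. For large $M$, we thus obtain the claim on $NS(u')-NS(u)$. The bound $u'-u\prec\nu^\eta$ is clear. In the original time variable, $w$ vanishes for $t\le-2\ell/(vh)$, and $\ell/(vh)\le\nu^{-1/2}$.

\medskip
It remains to exhibit the new layer. Take $\ell'=\delta\ell$, $L'=\ell$ and $v'=\nu^\eta v$. The bounds \eqref{L1} for these parameters follow from those on $u$ and from the definition of $\cC$, since $d\gtrsim\min(\rho+\delta,1)$.

Let $S'$ be the set of points $x$ such that
$$\operatorname{dist}(x,S)\le1/h,\qquad|e^{i\alpha x_1}-1|\le\nu^\eta,$$
and, in case (A), $|x_2-x_2^0|\le\nu^\eta$. In case (A), $|S'|\approx\nu^{2\eta}$. In case (B), on each line $x_2=\text{const}$, the $1/h$-neighborhood of the slice of $S$ is a union of intervals many wavelengths long. Hence $|S'|\gtrsim\nu^\eta|S|$.

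Let $t=0$, $x\in S'$, $z\le1/2$ and $Y=z/\delta$. We have $\bar u\prec z/v=\delta Y/v$ and $w-w^{(1)}\prec\nu^{2\eta}$. Also $\varphi-g=\cO(\nu^\eta+\delta Y)$. Using \eqref{bshape}, we obtain
$$\nu^{-\eta}(\bar u+w)-\R\big[g(1-e^{-\sqrt\lambda Y})\big]\prec\nu^\eta+\frac{\delta Y}{v\nu^\eta}\lesssim\nu^\eta(1+Y).$$
For $z\ge1/2$ the same bound is trivial, because the left side is $\prec1/(v\nu^\eta)\lesssim\nu^\eta/\delta$. Finally, $\lambda=-i\alpha c$ has positive real part and nonzero imaginary part. So the new profile is a Stokes profile, and \eqref{L2} holds.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Fix $\eps>0$ and $N\ge1$. Choose $n$ with $2^{-n}<\eps/2$. The number $\eta$ will be small in terms of $n$ and $\eps$.

By Lemma \ref{ancient}, $u^0-Ue=\cO(e^{\gamma\nu t})$ with all derivatives. Put $T=(N/\gamma)\,\nu^{-1}\log\nu^{-1}$. Multiply $u^0-Ue$ by a cutoff in time that vanishes for $t\le-T$ and equals $1$ for $t\ge1-T$, and add back $Ue$. The resulting admissible flow is laminar for $t\le-T$ and solves \eqref{NS} with a force $\cO(\nu^N)$ in $C^N$.

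Apply Proposition \ref{step} to this flow, once in case (A) and then $n-1$ times in case (B). The $j$th layer has the parameters
$$v_j=\nu^{j\eta},\qquad\ell_j\approx(\nu\ell_{j-1}/v_{j-1})^{1/2},\qquad L_j\approx\ell_{j-1},\qquad|S_j|\gtrsim\nu^{2j\eta},$$
where $\ell_0=v_0=1$. By induction,
$$\ell_j\approx\nu^{1-2^{-j}+\cO(\eta)},$$
with the constant in $\cO(\eta)$ depending only on $n$. For the $j$th layer, both $h$ and $\delta$ are therefore $\nu^{2^{-j-1}+\cO(\eta)}$. So \eqref{cond} holds at every step if $\eta$ is small.

The final flow $u$ is laminar at $t=-T$, is bounded by $2\max U$, and solves \eqref{NS} with a force $\cO(\nu^N)$ in $C^N$. Let $V$ be the profile of its last layer. Interpolating between \eqref{L1} and \eqref{L2}, as in the proof of \eqref{Dbound}, we get
$$\frac{\ell_n}{v_n}\D_zu_1(0,x,z)-V_1'(z/\ell_n)\prec\nu^\eta\qquad\text{for }x\in S_n,\ z\le\ell_n .$$
Since $V_1'(0)=\R\sqrt\lambda>0$, it follows that on $S_n$
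$$\D_zu_1(0,x,0)\gtrsim\frac{v_n}{\ell_n}\approx\nu^{-1+2^{-n}+\cO(\eta)},$$
and that
$$\nu\int_{\{z\le\ell_n\}}|\nabla u(0)|^2\gtrsim\frac{\nu\,|S_n|\,v_n^2}{\ell_n}\gtrsim\nu^{2^{-n}+\cO(\eta)}.$$
For small $\eta$, and after a translation in time, this gives \eqref{shear} and \eqref{diss} with the fixed exponent $\eps$, for all small $\nu$.

The constants $L_1,L_2,R_0$ do not depend on $\eps$ or $N$. Taking $\eps=1/m$ and $N=m+1$, we find $\nu_m>0$ such that, for $\nu\le\nu_m$, the conclusions hold with exponent $1/m$, with $\|f^\nu\|_{C^m}\le\nu^m$ and with $T\le\nu^{-1}\log^2\nu$. We may assume that $\nu_m$ decreases to $0$. Using the $m$th solution for $\nu_{m+1}<\nu\le\nu_m$ completes the proof. \qed

\begin{thebibliography}{99}
\small
\bibitem{BDG} D. Bian, S. Dai and E. Grenier, Subcritical bifurcations of shear flows, arXiv:2603.06322.
\bibitem{BG} D. Bian and E. Grenier, Instability of shear layers and Prandtl's boundary layers, arXiv:2401.15679.
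\bibitem{CB} C. S. Campolina and J. Bec, Boundary-layer detachment and infinite-Reynolds limit of two-dimensional wall-bounded flows, arXiv:2611.15239.
\bibitem{CDLZ} Q. Chen, S. Ding, Z. Lin and Z. Zhang, Nonlinear stability for 3-D plane Poiseuille flow in a finite channel, arXiv:2310.11694.
\bibitem{CHT} S. J. Cowley, L. M. Hocking and O. R. Tutty, The stability of solutions of the classical unsteady boundary-layer equation, Phys. Fluids 28 (1985).
\bibitem{DHW} K. Deguchi, P. Hall and A. Walton, The emergence of localized vortex--wave interaction states in plane Couette flow, J. Fluid Mech. 721 (2013).
\bibitem{FPS} S. Friedlander, N. Pavlovi\'c and R. Shvydkoy, Nonlinear instability for the Navier--Stokes equations, Comm. Math. Phys. 264 (2006).
\bibitem{GVD} D. G\'erard-Varet and E. Dormy, On the ill-posedness of the Prandtl equation, J. Amer. Math. Soc. 23 (2010).
\bibitem{GP} K. Golden and G. Papanicolaou, Bounds for effective parameters of heterogeneous media by analytic continuation, Comm. Math. Phys. 90 (1983).
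\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, Comm. Pure Appl. Math. 53 (2000).
\bibitem{GGN} E. Grenier, Y. Guo and T. Nguyen, Spectral instability of general symmetric shear flows in a two-dimensional channel, Adv. Math. 292 (2016); theorem number as in arXiv:1402.1395.
\bibitem{GN1} E. Grenier and T. Nguyen, Sublayer of Prandtl boundary layers, Arch. Ration. Mech. Anal. 229 (2018).
\bibitem{GN2} E. Grenier and T. Nguyen, $L^\infty$ instability of Prandtl layers, Ann. PDE 5 (2019).
\bibitem{GN3} E. Grenier and T. Nguyen, On nonlinear instability of Prandtl's boundary layers: the case of Rayleigh's stable shear flows, J. Math. Pures Appl. 184 (2024).
\bibitem{HH} P. Hall and N. J. Horseman, The linear inviscid secondary instability of longitudinal vortex structures in boundary layers, J. Fluid Mech. 232 (1991).
\bibitem{Henry} D. Henry, Geometric Theory of Semilinear Parabolic Equations, Lecture Notes in Math. 840, Springer, 1981.
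\bibitem{Her} T. Herbert, Secondary instability of boundary layers, Annu. Rev. Fluid Mech. 20 (1988).
\bibitem{Ho} L. M. Hocking, Long wavelength disturbances to non-planar parallel flow, J. Fluid Mech. 31 (1968).
\bibitem{Kato} T. Kato, Remarks on zero viscosity limit for nonstationary Navier--Stokes flows with boundary, in Seminar on Nonlinear Partial Differential Equations, Springer, 1984.
\bibitem{LWZ} H. Li, Y. Wang and Z. Zhang, Neutral curves and traveling waves in plane Poiseuille flow, arXiv:2607.21265.
\bibitem{Ng} N. Nguyen van yen, M. Waidmann, R. Klein, M. Farge and K. Schneider, Energy dissipation caused by boundary layer instability at vanishing viscosity, J. Fluid Mech. 849 (2018).
\bibitem{OP} S. A. Orszag and A. T. Patera, Secondary instability of wall-bounded shear flows, J. Fluid Mech. 128 (1983).
\bibitem{Sq} H. B. Squire, On the stability for three-dimensional disturbances of viscous fluid flow between parallel walls, Proc. Roy. Soc. A 142 (1933).
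\bibitem{WB} S. J. Walters and A. P. Bassom, The critical Reynolds number of plane Poiseuille flow: existence, rigorous enclosure, and spectral stability below it, arXiv:2612.03003.
\end{thebibliography}

\end{document}
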